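\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dimH}{\dim_{H}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}

\title{On measures of full dimension for expanding toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be the endomorphism of $\T^d$ given by an expanding integer matrix $A$, and let $K$ be a compact invariant set. We show that if $K$ has the specification property, then exactly one ergodic measure on $K$ has the Hausdorff dimension of $K$, and this measure is Bernoulli. This proves a conjecture of Gatzouras and Peres for all expanding linear toral endomorphisms. The dimension is computed from iterated sums over the fibres of a chain of algebraic factors. We also determine the matrices for which every compact invariant set carries a measure of full dimension. This holds if and only if algebraically conjugate eigenvalues of $A$ always have equal modulus, or all powers of $A$ have irreducible characteristic polynomial. For every other $A$, some compact invariant set has dimension strictly larger than the supremum of the dimensions of its invariant measures. Such matrices exist precisely when $d\geq 3$.
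\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a $d\times d$ integer matrix whose eigenvalues have modulus greater than one, $T$ the induced endomorphism of $\T^d$, and $K$ a compact invariant set. An invariant measure on $K$ has \emph{full dimension} if its Hausdorff dimension equals that of $K$. For which $A$ does every $K$ carry such a measure? If $K$ has the specification property, is there exactly one ergodic measure of full dimension, and how random is it?

These questions were raised for general expanding maps by Gatzouras and Peres \cite{GP1,GP2}, who conjectured that specification implies existence, uniqueness and mixing. When the derivative is not constant, uniqueness can fail, by Barral and Feng \cite{BF1}, and so can existence, by Das and Simmons \cite{DS}. For linear maps the known results are positive. Extending the work of Bedford \cite{Be} and McMullen \cite{Mc}, Kenyon and Peres \cite{KP} found a measure of full dimension on every $K$ when $T$ is a direct sum of conformal endomorphisms, or when the eigenvalues are roots of integers; see also \cite{GP1,FH}. Feng \cite{F1} proved uniqueness for diagonal $A$ and sets coded by subshifts with weak specification. For general $A$, a recent preprint of Kirat \cite{Ki} treats existence on integral self-affine sets, that is, on images of full shifts, by a perturbation method. We do not use it.

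Our starting point is the way Yayama \cite{Y} studies the image of a Gibbs measure under a factor map. The image need not have a regular potential, so she works with the sums of the weights over the fibres of the factor map. Specification makes the resulting partition sums multiplicative up to a constant \cite[Lemma 3.8]{Y}, and this takes the place of regularity in the proof of uniqueness. Fibre sums are used in a related way in \cite{F1,BF2}, and their iterated form goes back to \cite{Mc,KP}.

There are two obstacles to using this idea for a general matrix. The strongly expanded subspaces are usually irrational, so they define no factor maps and there are no fibres to sum over. Moreover, the natural dimension functional is concave but not affine in the measure, so its maximum need not be attained at an ergodic measure.

In Section \ref{sec:spec} we ask what happens under specification. We show that $K$ itself selects a finite chain of quotient tori, as the solution of a minimax problem, and we form the fibre sums along this chain. In Theorem \ref{main1} we obtain, for every expanding $A$, a formula for $\dimH K$ and the existence, uniqueness and Bernoulli property of the ergodic measure of full dimension. Corollary \ref{sofic} gives existence and uniqueness on images of irreducible sofic shifts.

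In Section \ref{sec:gap} we ask what remains without specification. Theorem \ref{main2} characterizes the matrices for which every compact invariant set carries a measure of full dimension. For all other matrices, even the variational principle for dimension fails. In particular, the theorem of Kenyon and Peres holds for all expanding endomorphisms of $\T^2$ and is false on $\T^3$ (Corollary \ref{lowdim}).

Both theorems need an auxiliary fact about projections of a single ergodic measure, Proposition \ref{proj}. It belongs to the line of work begun by Hochman \cite{H1,H2} and continued in \cite{JR,R1,OA,KK,R2}. Since we need it with repeated eigenvalues, rotations and Jordan blocks, we include a proof in Section \ref{sec:proj}.

\section{Background}\label{sec:back}

Put $V=\R^d$ and identify a point of $\T^d$ with its representative in $[0,1)^d$. An \emph{invariant set} is a nonempty compact $K\subseteq\T^d$ with $TK\subseteq K$, and $M(K,T)$ is the set of invariant Borel probability measures on it. We set $\dimH\mu=\inf\{\dimH Z:\mu(Z)=1\}$. Being locally bi-Lipschitz, $T$ preserves the dimensions of sets and measures.

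We say that $K$ has the \emph{specification property} if for each $\epsilon>0$ there is $p$ such that, for all $x,y\in K$ and $n,m\geq1$, some $z\in K$ satisfies
\begin{equation}\label{spec}
d(T^iz,T^ix)\leq\epsilon\ \ (0\leq i\leq n),\qquad d(T^{n+p+i}z,T^iy)\leq\epsilon\ \ (0\leq i\leq m).
\end{equation}
Bowen's specification implies this. For a finite $\cD\subset\Z^d$, the map $\Theta(\omega)=\sum_{k\geq1}A^{-k}\omega_k \bmod \Z^d$ intertwines the shift on $\cD^{\N}$ with $T$. It sends subshifts with specification to sets with specification.

Write $A=A_eA_hA_u$ with commuting elliptic, positive semisimple and unipotent factors. Fix an inner product for which $A_e$ is orthogonal and $\lambda|v|\leq|Av|\leq R|v|$ with $\lambda>1$. (Start from an $A_e$-invariant one and sum its pullbacks by $A^{-k}$, $k\geq0$.)

Let $N=N(A)$ be the order of the torsion subgroup of the group generated by the numbers $z/|z|$, where $z$ runs over the eigenvalues. Then $N(A^{Nk})=1$ for $k\geq1$, and the closure $\cR$ of $\{A_e^{Nn}:n\in\Z\}$ is a connected torus. Since $z\mapsto z^k$ is injective on the spectrum of $A^N$, the matrix $A^N$ is a polynomial in $A^{Nk}$. Hence a subspace invariant under some power of $A$ is invariant under $A^N$.

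Let $\chi_1<\dots<\chi_s$ be the logarithms of the moduli of the eigenvalues and $V=E_1\oplus\dots\oplus E_s$ the corresponding splitting. Put
\[
F_j=E_{j+1}\oplus\dots\oplus E_s,\qquad w_j=\frac1{\chi_j}-\frac1{\chi_{j+1}}>0,
\]
where $F_s=0$ and $1/\chi_{s+1}=0$. For an invariant subspace $U$ put
\[
\Lambda(U)=\log|\det (A|_U)|,\qquad \Lambda_j(U)=\Lambda(U)-\Lambda(U\cap F_j)=\sum_{i\leq j}\chi_i\dim(U\cap E_i).
\]

Let $\cL$ be the set of rational invariant subspaces, which may be infinite. Each $W\in\cL$ gives a factor map $\pi_W:\T^d\to V/(W+\Z^d)$. Let $h_W(\mu)$ be the entropy of $\pi_W\mu$, and $h=h_0$. The factor is expanding, so $h_W$ is affine and upper semicontinuous. The pair $(\pi_W,\pi_{W'})$ determines $\pi_{W\cap W'}$ up to finitely many choices, and $\pi_{W+W'}$ is a common factor of $\pi_W$ and $\pi_{W'}$. Therefore
\begin{equation}\label{submod}
h_{W+W'}+h_{W\cap W'}\leq h_W+h_{W'}.
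\end{equation}

We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy. We write $X\prec Y$ if $Y$ determines $X$ up to boundedly many possibilities; then $H(X\mid Y)=O(1)$. Such bounds may depend on the subspaces involved, but not on the lengths of orbits. For each subspace $F$ choose, measurably in $F$, an orthonormal basis of $F^\perp$. Let $[v]_F$ be the vector of integer parts of the coordinates of the projection of $v$ to $F^\perp$.

The role of words of length $n$ is played by
\[
t_n(x)=A^nx-T^nx\in\Z^d .
\]
Fix a small $\epsilon>0$. If $d(T^ix,T^iz)\leq\epsilon$ for $0\leq i\leq n$, then $x-z=k+\eta$ with $k\in\Z^d$ bounded and, by induction on $i$, $|A^i\eta|\leq\epsilon$ for $i\leq n$. Hence, for a fixed finite $B\subset\Z^d$,
\begin{equation}\label{shadow}
t_n(x)-t_n(z)\in A^nB+B,\qquad d(T^ix,T^iz)\leq\lambda^{i-n}\quad(0\leq i\leq n).
\end{equation}

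\begin{lemma}\label{words}
Let $W\in\cL$.
\begin{enumerate}
\item[(i)] If $\mu$ is invariant, then $H_\mu(t_n\bmod W)\geq nh_W(\mu)-O(1)$.
\item[(ii)] If $\nu_k$ are probability measures, $n_k\to\infty$ and $\frac1{n_k}\sum_{i<n_k}T^i\nu_k\to\mu$, then $\limsup_k \frac{1}{n_k}H_{\nu_k}(t_{n_k}\bmod W)\leq h_W(\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y=\pi_Wx$. Then $y\prec(T^ny,\ t_n\bmod W)$. Also $H_\mu(y\mid T^ny)=nh_W(\mu)$, because the factor has a finite one-sided generator. This gives (i).

For (ii), take a finite partition of the factor into small sets with $\pi_W\mu$-null boundaries. The argument for (\ref{shadow}), applied in $V/W$, shows that the itinerary of $y$ up to time $n$ determines $t_n\bmod W$ up to boundedly many possibilities. Misiurewicz's argument \cite[proof of Theorem 8.6]{W} bounds the upper limit of the normalized entropies of these itineraries by $h_W(\mu)$.
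\end{proof}

\begin{lemma}\label{cover}
For an invariant subspace $F$, any $W\in\cL$ and any probability measure $\nu$,
\[
H_\nu([A^nx]_F)\leq H_\nu(t_n\bmod W)+n\big(\Lambda(W)-\Lambda(W\cap F)\big)+O(1).
\]
\end{lemma}
\begin{proof}
If $t_n(x)-t_n(x')\in W$, then $A^n(x-x')$ is within a bounded distance of $A^nB_W$, where $B_W$ is a fixed ball in $W$. The image of $A^nB_W$ in $(W+F)/F$ is an ellipsoid which contains a fixed ball and has volume $O(e^{n(\Lambda(W)-\Lambda(W\cap F))})$. The number of unit cells near a translate of it is at most a constant times this volume.
\end{proof}

\begin{proposition}\label{proj}
Let $\mu$ be ergodic. For each invariant subspace $F$ the limit $h(\mu;F)=\lim_n\frac1nH_\mu([A^nx]_F)$ exists, and
\begin{equation}\label{LY}
\dimH\mu=\sum_{j=1}^sw_j\,h(\mu;F_j).
\end{equation}
If $\mu$ is also ergodic for $T^N$, then
\begin{equation}\label{minW}
h(\mu;F)=\min_{W\in\cL}\{h_W(\mu)+\Lambda(W)-\Lambda(W\cap F)\}.
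\end{equation}
\end{proposition}

Formula (\ref{LY}) is the Ledrappier--Young formula, which we take from \cite{F2}. The proof of the proposition is deferred to Section \ref{sec:proj}. For any invariant $\mu$ define
\[
D(\mu)=\sum_{j=1}^sw_j\inf_{W\in\cL}\{h_W(\mu)+\Lambda_j(W)\}.
\]
This function is concave and upper semicontinuous. By Lemmas \ref{words} and \ref{cover} with $F=0$, the infimum for $j=s$ is attained at $W=0$. The same lemmas and Proposition \ref{proj} give
\begin{equation}\label{dimD}
\dimH\mu\leq D(\mu)\ \text{ for ergodic }\mu,\ \text{ with equality if $\mu$ is $T^N$-ergodic.}
\end{equation}

\section{Measures of full dimension on sets with the specification property}\label{sec:spec}

In this section we express the dimension of an invariant set $K$ through fibre sums, and use these sums to identify the measure of full dimension.

A \emph{weight} is a finitely supported function $\alpha\geq0$ on $\{1,\dots,s\}\times\cL$ with $\sum_W\alpha(j,W)=w_j$ for all $j$ and $\alpha(s,0)=w_s$. Put
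\[
C(\alpha)=\sum_{j,W}\alpha(j,W)\Lambda_j(W),\qquad \Phi_\alpha(\mu)=C(\alpha)+\sum_{j,W}\alpha(j,W)h_W(\mu).
\]
Thus $D=\inf_\alpha\Phi_\alpha$. We call $\alpha$ a \emph{chain weight} if the subspaces in its support form a chain $0=W_0\subsetneq\dots\subsetneq W_r$. In that case put $W_{r+1}=V$, $a_i=\sum_j\alpha(j,W_i)$ and $b_i=a_0+\dots+a_i$. Note that $a_0\geq w_s>0$.

Let $B_n=t_n(K)$, and let $B_n^i$ be its image in $V/W_i$. Define functions $g_n^i$ on $B_n^i$ by
\[
g_n^0=1,\qquad g_n^{i+1}(y)=\Big(\sum_{z\in B_n^i,\ z\mapsto y}g_n^i(z)^{1/b_i}\Big)^{b_i}.
\]
The set $B_n^{r+1}$ is a single point, and we denote the value of $g_n^{r+1}$ there by $Z_n(\alpha)$.

\begin{theorem}\label{main1}
Let $T$ be an expanding linear endomorphism of $\T^d$ and $K$ an invariant set with the specification property. Then there is exactly one ergodic $\mu\in M(K,T)$ with $\dimH\mu=\dimH K$. Its natural extension is Bernoulli. Moreover,
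\begin{equation}\label{formula}
\dimH K=\max_{M(K,T)}D=\min_\alpha\Big\{C(\alpha)+\lim_{n\to\infty}\frac1n\log Z_n(\alpha)\Big\},
\end{equation}
where $\alpha$ runs over the chain weights.
\end{theorem}

\begin{coro}\label{sofic}
If $X\subseteq\cD^\N$ is an irreducible sofic shift, with $\cD\subset\Z^d$ finite, then $\Theta(X)$ carries exactly one ergodic measure of full dimension.
\end{coro}

The first three lemmas hold for every invariant set $K$. The first uses the averaging over scales of \cite{KP}.

\begin{lemma}\label{upper}
$\dimH K\leq\max_{M(K,T)}D$.
\end{lemma}
\begin{proof}
Let $0<\delta<\dimH K$. By Frostman's lemma there is a probability measure $\nu$ on $K$ giving mass $O(\rho^\delta)$ to balls of radius $\rho$. Put $H_j(n)=H_\nu([A^nx]_{F_j})$. For $u\geq1$ let $n_j=\lfloor u/\chi_j\rfloor$, $n_{s+1}=0$ and $X_j=[A^{n_j}x]_{F_j}$.

The variable $X_j$ determines the $E_j$-component of $x$ to within $e^{-u+o(u)}$. Hence $H(X_1,\dots,X_s)\geq\delta u-o(u)$. For $j<s$, the variable $X_j'=[A^{n_{j+1}}x]_{F_j}$ satisfies $X'_j\prec X_j$ and $X'_j\prec X_{j+1}$. So $H(X_j\mid X_{j+1})\leq H(X_j)-H(X_j')+O(1)$, and
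\[
\sum_{j=1}^s\big(H_j(n_j)-H_j(n_{j+1})\big)\geq\delta u-o(u).
\]
Integrate against $du/u^2$ over $[1,L]$ and rescale the variable in each term. Since $H_j(n)=O(n+1)$, this gives
\[
\int_1^L\sum_jw_jH_j(\lfloor u\rfloor)\,\frac{du}{u^2}\geq(\delta-o(1))\log L .
\]
Thus $\limsup_n\frac1n\sum_jw_jH_j(n)\geq\delta$. Take a subsequence realizing this upper limit along which $\frac1n\sum_{i<n}T^i\nu$ converges to some $\mu$. Lemmas \ref{cover} and \ref{words}(ii) give $D(\mu)\geq\delta$.
\end{proof}

Next we find the chain of factors. Replacing two subspaces by their sum and intersection is the usual uncrossing device for submodular functions \cite{L}. Since $\cL$ may be infinite, we must also show that the subspaces in a minimizing sequence stabilize.

\begin{lemma}\label{chain}
There is a chain weight $\alpha$ with $\max_{M(K,T)}\Phi_\alpha=\max_{M(K,T)}D$.
\end{lemma}
\begin{proof}
Put $\Psi(\alpha)=\max\Phi_\alpha$ and $\Delta=\max D$. The function $\Phi_\alpha(\mu)$ is affine in each variable and upper semicontinuous on the compact convex set $M(K,T)$. By the minimax theorem \cite{Fa}, $\inf_\alpha\Psi(\alpha)=\Delta$. Also, $\Psi$ is convex and is Lipschitz for the $\ell^1$ norm.

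Regard $\chi_1\alpha$ as the law of a random pair $(j,W)$, and let $Q(\alpha)=\E(\dim W)^2$. Take two independent such pairs and label them $(j,W)$, $(j',W')$ so that $j\leq j'$. Replace them by $(j,W+W')$ and $(j',W\cap W')$, and select one of these by a fair coin. The resulting law is $\chi_1\alpha'$ for a weight $\alpha'$. We have
\[
\Lambda_j(W+W')-\Lambda_j(W)=\Lambda_j(W')-\Lambda_j(W\cap W')\leq\Lambda_{j'}(W')-\Lambda_{j'}(W\cap W').
\]
Together with (\ref{submod}), this gives $\Phi_{\alpha'}\leq\Phi_\alpha$. Further,
\begin{align}
Q(\alpha')-Q(\alpha)&=\E\big[(\dim W-\dim (W\cap W'))(\dim W'-\dim (W\cap W'))\big]\notag\\
&\geq\PP(W,W'\text{ are incomparable}).\label{gain}
\end{align}

Let $Q^*=\lim_{\delta\downarrow0}\sup\{Q(\alpha):\Psi(\alpha)\leq\Delta+\delta\}$. Choose $\alpha_k$ with $\Psi(\alpha_k)\to\Delta$ and $Q(\alpha_k)\to Q^*$. Apply (\ref{gain}) to $\alpha=(\alpha_k+\alpha_l)/2$. As $k,l\to\infty$ we have $\Psi(\alpha')\to\Delta$, so $\limsup Q(\alpha')\leq Q^*=\lim Q(\alpha)$. Hence independent subspaces drawn from $\alpha_k$ and $\alpha_l$ are comparable with probability tending to one.

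Pass to a subsequence along which the law of $(j,\dim W)$ converges. Fix a dimension $e$ of positive limiting probability, and let $\beta_k$ be the law of $W$ under $\alpha_k$ given $\dim W=e$. Comparable subspaces of equal dimension coincide, so
\[
\sum_W\beta_k(W)\beta_l(W)\to1\qquad(k,l\to\infty).
\]
The case $k=l$ shows that $\beta_k$ has an atom of mass tending to one. The general case shows that this atom is the same for all large $k$. Therefore $\alpha_k$ converges in $\ell^1$ to a weight $\alpha$ whose subspaces are pairwise comparable, and $\Psi(\alpha)=\Delta$.
\end{proof}

Now fix any chain weight $\alpha$, write $Z_n=Z_n(\alpha)$, and put
\[
P=\max_{\mu\in M(K,T)}\sum_ia_ih_{W_i}(\mu).
\]
If $t\in B_n$ has law $q$, put $H^\alpha(q)=\sum_ia_iH(t\bmod W_i)$.

\begin{lemma}\label{fibre}
There is a probability measure $\hat q_n$ on $B_n$ with $H^\alpha(\hat q_n)=\log Z_n$ such that, for every probability measure $q$ on $B_n$,
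\begin{equation}\label{defect}
a_0\,\KL(q\,\|\,\hat q_n)\leq\log Z_n-H^\alpha(q).
\end{equation}
Moreover, $\frac1n\log Z_n\to P$.
\end{lemma}
\begin{proof}
Write $z_i=t\bmod W_i$. Define $\hat q_n$ by the conditional probabilities
\[
\hat q_n(z_i\mid z_{i+1})=\big(g_n^i(z_i)/g_n^{i+1}(z_{i+1})\big)^{1/b_i},\qquad0\leq i\leq r.
\]
Then $\sum_ib_i\log\hat q_n(z_i\mid z_{i+1})=-\log Z_n$. Since $H^\alpha(q)=\sum_ib_iH(z_i\mid z_{i+1})$, we obtain
\[
\log Z_n-H^\alpha(q)=\sum_ib_i\,\E_q\log\frac{q(z_i\mid z_{i+1})}{\hat q_n(z_i\mid z_{i+1})}.
\]
The expectations are nonnegative, their sum is $\KL(q\|\hat q_n)$, and $b_i\geq a_0$. This proves the first assertion.

Lemma \ref{words}(i) now gives $\log Z_n\geq nP-O(1)$. Lemma \ref{words}(ii), applied to measures on $K$ under which $t_n$ has law $\hat q_n$, gives $\limsup\frac1n\log Z_n\leq P$.
\end{proof}

For the rest of the section $K$ has the specification property, and $p$ is the gap for the $\epsilon$ of (\ref{shadow}). For each $n$ and $u\in B_n$ choose $x_u\in K$ with $t_n(x_u)=u$. For $u\in B_n$ and $v\in B_m$ choose $z$ as in (\ref{spec}) for $x_u,x_v$, and put $u*v=t_{n+p+m}(z)$. If $u,v$ are independent with laws $q,q'$, let $q*q'$ be the law of $u*v$. The next lemma is our counterpart of \cite[Lemma 3.8]{Y}.

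\begin{lemma}\label{glue}
Uniformly in $n,m,q,q'$, we have $H^\alpha(q*q')\geq H^\alpha(q)+H^\alpha(q')-O(1)$. Consequently $\log Z_n=nP+O(1)$.
\end{lemma}
\begin{proof}
Let $W=W_i$. The image of $\Z^d$ in $V/W$ is discrete, and $t_k(z)=A^{k-l}t_l(z)+O(1)$ for $k\leq l$. So, modulo $W$, the vector $u*v$ determines $t_n(z)$ and $t_{n+p}(z)$ up to boundedly many possibilities. The same is then true of
\[
t_m(T^{n+p}z)=t_{n+p+m}(z)-A^mt_{n+p}(z).
\]
By (\ref{shadow}), $(u\bmod W,\ v\bmod W)\prec u*v\bmod W$. Independence gives the first assertion.

Taking $q=\hat q_n$ and $q'=\hat q_m$, we find a constant $C_0$ with $\log Z_{n+p+m}\geq\log Z_n+\log Z_m-C_0$. Thus $\log Z_{n-p}-C_0$ is superadditive in $n>p$, so it is at most $nP$. The lower bound was obtained in the proof of Lemma \ref{fibre}.
\end{proof}

\begin{proposition}\label{unique}
The function $\Phi_\alpha$ has a unique maximizer $\mu$ in $M(K,T)$. It is ergodic for every power of $T$, and its natural extension is Bernoulli.
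\end{proposition}
\begin{proof}
Let $\mu$ be any maximizer and $q_n$ the law of $t_n$ under $\mu$. Each term of $H^\alpha(q_n)$ is bounded below by Lemma \ref{words}(i), while $H^\alpha(q_n)\leq\log Z_n\leq nP+O(1)$. Hence $H^\alpha(q_n)=nP+O(1)$ and, since $a_0>0$,
\begin{equation}\label{excess}
H_\mu(t_n)\leq nh(\mu)+O(1).
\end{equation}
By (\ref{defect}) and Lemma \ref{glue}, there is $C_1$ such that
\begin{equation}\label{KLbound}
\KL(q_n*q_m\,\|\,\hat q_{n+p+m})\leq C_1\qquad\text{for all }n,m.
\end{equation}

Suppose that $\mu$ is not $T^k$-ergodic. For a continuous function $\varphi$ and a multiple $L$ of $k$, put $\varphi_L=\frac kL\sum_{i<L/k}\varphi\circ T^{ki}$. We can choose $\varphi$ and $c>0$ so that each of the sets $\{\lim\varphi_L>1\}$ and $\{\lim\varphi_L<-1\}$ has measure greater than $c$. Fix $M$. For $1\leq l<M$, let $G_l$ be the set of $u\in B_{ML}$ for which $\varphi_L(T^{iL}x_u)$ is positive when $0\leq i<l$ and negative when $l\leq i<M$. These sets are disjoint.

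Take independent points $x,y$ of law $\mu$, and let $u=t_{lL-p}(x)$ and $v=t_{(M-l)L}(y)$. By the ergodic theorem, for large $L$ we have with probability at least $c^2$
\[
\varphi_L(T^{iL}x)>1\ \ (0\leq i<l),\qquad\varphi_L(T^{iL}y)<-1\ \ (0\leq i<M-l).
\]
Points with the same $t_n$ are $O(\lambda^{i-n})$-close at time $i\leq n$. Together with (\ref{shadow}), this shows that the orbit of $x_{u*v}$ follows that of $x$ until time $lL$, and then that of $y$, with errors whose sum is bounded independently of $L$. So $u*v\in G_l$ on the above event when $L$ is large.

For any measures $q,\hat q$ and any set $G$ we have $\KL(q\|\hat q)\geq-q(G)\log\hat q(G)-\log2$. Thus (\ref{KLbound}) gives
\[
\hat q_{ML}(G_l)\geq\exp\big(-(C_1+\log2)/c^2\big),\qquad1\leq l<M,
\]
which is impossible for large $M$. Hence every maximizer is ergodic for every power of $T$. The maximizers form a convex set, so there is only one.

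For the Bernoulli property, let $\cD$ be a complete set of residues of $\Z^d/A\Z^d$. Then $\Theta:\cD^\N\to\T^d$ is onto, and $\mu$ has an ergodic lift $\hat\mu$. The vector $\sum_{k\leq n}A^{n-k}\omega_k$ determines $\omega_1\dots\omega_n$. It differs from $t_n(\Theta\omega)$ by an element of $A^nB'+B'$, with $B'$ a fixed finite set. So (\ref{excess}) gives
\[
H_{\hat\mu}(\omega_1\dots\omega_n)\leq nh(\hat\mu)+O(1).
\]
Therefore, in the natural extension of $\hat\mu$, the past and the future have finite mutual information.

The Pinsker algebra is the tail of both the past and the future. It thus has finite entropy, and by ergodicity it consists of $k$ cyclically permuted atoms, for some $k$. Condition on one atom. The future then has trivial tail, and the joint law of past and future has a density with respect to the product of their laws. Restrict this joint law to the past and the future after time $n$. The resulting densities form a reverse martingale for the product measure, and they converge to $1$ in $L^1$. This is the weak Bernoulli property for the $k$th power of the shift.

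The conditioned measure projects to a $T^k$-invariant measure absolutely continuous with respect to $\mu$, hence to $\mu$. Weak Bernoulli processes are Bernoulli, and so are factors and roots of Bernoulli automorphisms \cite{O}. The proposition follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main1}}]
Take $\alpha$ from Lemma \ref{chain}. Since $D\leq\Phi_\alpha$ and the two maxima agree, each maximizer of $D$ maximizes $\Phi_\alpha$. So the measure $\mu$ of Proposition \ref{unique} is the only maximizer of $D$. It is $T^N$-ergodic, and (\ref{dimD}) and Lemma \ref{upper} give
\[
\dimH K\geq\dimH\mu=D(\mu)\geq\dimH K .
\]
By (\ref{dimD}), any ergodic measure of full dimension maximizes $D$, and therefore equals $\mu$. The last equality in (\ref{formula}) follows from Lemmas \ref{chain} and \ref{fibre}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{sofic}}]
The set $\Theta(X)$ is a factor of an irreducible shift of finite type. So it equals $\bigcup_{i<k}T^iK_0$, where $K_0$ is invariant and has specification for $T^k$. Let $\mu_0$ be the measure given by Theorem \ref{main1} on $K_0$. Then $\frac1k\sum_{i<k}T^i\mu_0$ is ergodic and has full dimension.

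Conversely, the $T^k$-ergodic components of an ergodic measure of full dimension are permuted cyclically by $T$. All of them have full dimension and one is carried by $K_0$, so that one is $\mu_0$.
\end{proof}

\section{The characterization of endomorphisms with measures of full dimension}\label{sec:gap}

In this section we drop the specification property. We say that $A$ \emph{has a gap} if there are compact sets $K_0\subset K$ such that $TK=K$, every measure in $M(K,T)$ is carried by $K_0$, and $\dimH K_0<\dimH K$.

\begin{theorem}\label{main2}
Let $A$ be an expanding integer matrix. Every invariant set carries an ergodic measure of full dimension if and only if one of the following holds.
\begin{enumerate}
\item[(a)] Eigenvalues of $A$ which are conjugate over $\Q$ have the same modulus.
\item[(b)] The characteristic polynomial of $A^k$ is irreducible over $\Q$ for all $k\geq1$.
\end{enumerate}
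If neither holds, then $A$ has a gap.
\end{theorem}

\begin{coro}\label{lowdim}
If $d\leq2$, every invariant set carries an ergodic measure of full dimension. If $d\geq3$, the matrix $\left(\begin{smallmatrix}2&1\\1&4\end{smallmatrix}\right)\oplus2I_{d-2}$ has a gap.
\end{coro}
\begin{proof}
If $d\leq2$ and (a) fails, there are two conjugate eigenvalues of different moduli. Their $k$th powers are distinct conjugates, so (b) holds. The displayed matrix has eigenvalues $3\pm\sqrt2$ and $2$, so it satisfies neither condition.
\end{proof}

A gap will come from the concavity of $D$. We alternate between two digit sets in longer and longer runs. The Hausdorff dimension then depends on the averaged entropies of the two sets, whereas an ergodic measure uses only one of them.

Let $\cD_0,\cD_1\subset\Z^d$ be finite and nonempty. For $L\geq1$ let $\eta^L=(0^L1^L)^\infty$. Take independent $\omega_k$, uniform on $\cD_{\eta^L_k}$, and put $y_n^L=\sum_{k\leq n}A^{n-k}\omega_k$.

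\begin{lemma}\label{alternate}
Suppose that $N(A)=1$ and that the numbers $e_1,\dots,e_s\geq0$ satisfy
\[
\liminf_{n\to\infty}\frac1nH(y_n^L\bmod U)+\Lambda_j(U)\geq e_j\qquad\text{for all }L,\ j\text{ and }U\in\cL.
\]
Then there is a compact set $K=TK$ with $\dimH K\geq\sum_jw_je_j$, all of whose invariant measures are carried by its subset $\Theta(\cD_0^\N)\cup\Theta(\cD_1^\N)$.
\end{lemma}
\begin{proof}
For fixed $L$, the law of $\Theta(\omega)$ is invariant and ergodic for $T^{2L}$. The matrix $A^{2L}$ has the same invariant subspaces as $A$, and $y_n^L-t_n(\Theta\omega)\in A^nB'+B'$ for a finite set $B'$. So (\ref{minW}), applied to $A^{2L}$, gives a multiple $n(L)$ of $2L$ with
\[
H\big([y^L_{n(L)}]_{F_j}\big)\geq n(L)(e_j-1/L)\qquad\text{for all }j.
\]
Let $L_i$ increase to infinity so slowly that $l_i=n(L_i)$ is $O(i^{1/4})$. Let $\eta$ be the concatenation of the initial words of length $l_i$ of the sequences $\eta^{L_i}$. Let $\Sigma$ be the closure of the set of all shifts of the sequences $0^m\eta$, $m\geq0$, and put
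\[
K=\{\Theta(\omega):\text{for some }\eta'\in\Sigma,\ \omega_k\in\cD_{\eta'_k}\text{ for all }k\}.
\]
This set is a factor of the subshift of pairs $(\eta',\omega)$, and $TK=K$. The run lengths of $\eta$ tend to infinity. Hence $\Sigma$ contains the two constant sequences, and they carry all its invariant measures. Since invariant measures lift through factor maps, the assertion about measures follows.

To estimate the dimension, let $y_i$ be independent with the laws of $y^{L_i}_{l_i}$. Put $M_i=l_1+\dots+l_i$ and $x=\sum_iA^{-M_i}y_i\in V$. Then $x$ projects into $K$. Let $\iota_{ij}$ be minus the logarithm of the probability of the observed value of $[y_i]_{F_j}$. There are $e^{O(l_i)}$ possible values, so $\E\iota_{ij}^2=O(l_i^2)=O(i^{1/2})$. By Kolmogorov's strong law and Egorov's theorem,
\[
\sum_{i\leq k}(\iota_{ij}-\E\iota_{ij})=o(k)
\]
for all $j$, uniformly on an event $\Omega_0$ of positive probability.

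Fix $0<\delta<1$ and a ball $S$ of radius $e^{-u}$, with $u$ large. Let $k_j$ be the largest $k$ with $M_k\leq(1-\delta)u/\chi_j$, and let $k_{s+1}=0$. Then $k_1=o(u)$ and $M_{k_j}=(1-\delta)u/\chi_j+o(u)$. For $k_{j+1}<i\leq k_j$ put $\iota_i=\iota_{ij}$. On $\Omega_0$ we have
\[
\sum_{i\leq k_1}\iota_i\geq(1-\delta)u\sum_jw_je_j-o(u).
\]

For $i\leq k_j$, the image of $A^{M_i}S$ in $V/F_j$ has bounded diameter. Also, $A^{M_i}x$ is the sum of $y_i$, a function of $y_1,\dots,y_{i-1}$, and a bounded vector. So, given $y_1,\dots,y_{i-1}$, the condition $x\in S$ restricts $[y_i]_{F_j}$ to at most $C$ values. Each value contributes at most $1$ to the expectation of $e^{\iota_{ij}}$. Successive conditioning gives
\[
\E\Big[1_{\{x\in S\}}\exp\sum_{i\leq k_1}\iota_i\Big]\leq C^{k_1}=e^{o(u)}.
\]
Hence $\PP(\Omega_0\cap\{x\in S\})\leq\exp(-(1-\delta)u\sum_jw_je_j+o(u))$. Apply the mass distribution principle and let $\delta\to0$.
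\end{proof}

Below, a rational subquotient of $V$ is called \emph{irreducible} if the characteristic polynomial of $A$ on it is irreducible over $\Q$.

\begin{proposition}\label{twostep}
Suppose that $N(A)=1$, that $W\in\cL$, and that $W$ and $V/W$ are irreducible. If $A|_W$ has eigenvalues of different moduli, then some power of $A$ has a gap.
\end{proposition}
\begin{proof}
Every element of $\cL$ other than $0$, $W$ and $V$ is a complement of $W$. Put
\[
\Lambda'_j=\Lambda_j(V)-\Lambda_j(W),\qquad f(u)=\sum_jw_j\min\{u,\Lambda_j(W)\},\qquad\kappa=\sum_{j:\ \Lambda_j'>0}w_j>0.
\]
The function $f$ is concave. It has a corner at the smallest positive value $u_*$ of $\Lambda_j(W)$, and $u_*<\Lambda(W)$ by hypothesis. For small $\delta>0$ put
\[
u_0=u_*-\delta,\quad u_1=u_*+\delta,\quad v_0=(f(u_1)-f(u_0))/\kappa,\quad v_1=0.
\]
Let $\bar u=(u_0+u_1)/2$ and $\bar v=(v_0+v_1)/2$. Then $0<u_i<\Lambda(W)$ and $0\leq v_i<\chi_1$. The two numbers $f(u_i)+\kappa v_i$ are equal, so the corner gives
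\begin{equation}\label{strict}
f(\bar u)+\kappa\bar v>\max_{i=0,1}\{f(u_i)+\kappa v_i\}.
\end{equation}

These inequalities survive small changes of $u_0,u_1,v_0$. They are also preserved if we replace $A$ by $A^k$ and multiply $u_i,v_i$ by $k$. We may therefore assume that $e^{u_i}$ and $e^{v_i}$ are integers.

Let $W'\in\cL$ be a complement of $W$ if there is one, and let $W'=V$ otherwise. Let $\Gamma$ be the image of $W'\cap\Z^d$ in $V/W$. Choose $\cD_i''\subset W\cap\Z^d$ with $e^{u_i}$ elements, distinct modulo $A(W\cap\Z^d)$. Choose $\cD'_i\subset W'\cap\Z^d$ with $e^{v_i}$ elements whose images are distinct in $\Gamma/A\Gamma$. This is possible because the two quotient groups have orders $e^{\Lambda(W)}$ and $e^{\Lambda'_s}\geq e^{\chi_1}$. Put $\cD_i=\cD'_i+\cD''_i$.

A uniform digit in $\cD_i$ is the sum of independent uniform digits in $\cD_i'$ and $\cD_i''$. The class $y_n^L\bmod W$ determines all digits of the first kind, and $y_n^L$ determines all digits of both kinds. If $U$ is a complement of $W$, then $y_n^L\bmod U$ and the digits of the first kind determine those of the second. So $\liminf\frac1nH(y_n^L\bmod U)+\Lambda_j(U)$ is at least
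\[
\bar u+\bar v,\qquad\bar v+\Lambda_j(W),\qquad\bar u+\Lambda_j',\qquad\Lambda_j(W)+\Lambda_j'
\]
when $U$ is $0$, $W$, a complement of $W$, or $V$, respectively. Lemma \ref{alternate} therefore applies with
\[
e_j=\min\{\bar u,\Lambda_j(W)\}+\min\{\bar v,\Lambda'_j\}.
\]
A positive $\Lambda_j'$ is at least $\chi_1>\bar v$. So the resulting set $K$ has $\dimH K\geq f(\bar u)+\kappa\bar v$.

Now let $\mu$ be an invariant measure on $\Theta(\cD_i^\N)$. Then $h(\mu)\leq u_i+v_i$ and $h_W(\mu)\leq v_i$. Thus the $j$th infimum in $D(\mu)$ is at most $v_i+\min\{u_i,\Lambda_j(W)\}$.

If $\Lambda_j'=0$, we can omit $v_i$ from this bound. Indeed, the exponent $\chi_1$ then occurs on $W$ but not on $V/W$. The two characteristic polynomials are thus coprime, and $W'$ is a complement of $W$. We have $h_{W'}(\mu)\leq u_i$, so the subspaces $W'$ and $V$ give the bound $\min\{u_i,\Lambda_j(W)\}$.

By Lemma \ref{upper}, $\dimH\Theta(\cD_i^\N)\leq f(u_i)+\kappa v_i$. Now (\ref{strict}) completes the proof.
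\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}}]
Assume (a). Then each $F_j$ is rational, so $D\leq\sum_jw_jh_{F_j}$. The right side is affine and upper semicontinuous, so it has an ergodic maximizer $\mu\in M(K,T)$. The variables $[A^nx]_{F_j}$ and $t_n\bmod F_j$ determine each other up to boundedly many possibilities. Hence $h(\mu;F_j)=h_{F_j}(\mu)$. By (\ref{LY}) and Lemma \ref{upper}, $\mu$ has full dimension.

Assume (b). For $A^N$ we have $\cL=\{0,V\}$, so $D$ is a nondecreasing function of the entropy. By (\ref{dimD}) and Lemma \ref{upper}, an ergodic measure of maximal entropy for $T^N$ on $K$ has full dimension. The average of its images under $T^i$, $0\leq i<N$, is the required measure.

For the converse we first observe that gaps are inherited in three ways.
\begin{itemize}
\item A gap on an invariant subtorus is a gap on $\T^d$.
\item A gap on the quotient by $W\in\cL$ gives a gap on $\T^d$. Take the preimages of $K_0$ and $K$, which adds $\dim W$ to both dimensions.
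\item A gap $K_0\subset K$ for $A^k$ gives the gap $\bigcup_{i<k}T^iK_0\subset\bigcup_{i<k}T^iK$ for $A$. Indeed, a $T^k$-ergodic measure $\nu$ on the larger union is carried by some $T^iK$. Then $T^{k-i}\nu$ is carried by $K$, hence by $K_0$, and so $\nu$ is carried by $T^iK_0$.
\end{itemize}

Suppose that (a) and (b) fail. After passing to a power, $N(A)=1$, the characteristic polynomial is reducible, and (a) still fails. A maximal chain in $\cL$ then has at least two irreducible quotients, and one of them has eigenvalues of different moduli. Pass to the subquotient formed by this quotient and an adjacent one. It has an irreducible subspace $W$ with irreducible quotient.

If the two characteristic polynomials agree, $W$ has eigenvalues of different moduli. If they differ, the subquotient is a direct sum, and we take $W$ to be a summand with this property. Proposition \ref{twostep} and the observations above show that $A$ has a gap.
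\end{proof}

\section{Projections of ergodic measures and entropies of algebraic factors}\label{sec:proj}

It remains to prove Proposition \ref{proj}. As in \cite{H1,H2}, a loss of entropy which is not explained by exact coincidences forces local invariance under translations. We detect this invariance by Gaussian smoothing, a device used for self-similar measures in \cite{Kit}. The recurrence argument in Lemma \ref{tangent} is familiar from measure rigidity \cite{KS}. The use of bounded rank in Lemma \ref{coupling} is close to arguments in \cite{H1,R1}.

Let $\mu$ be ergodic, and let $(\Omega,\PP,T)$ be its natural extension, with coordinates $x_k\in[0,1)^d$, $k\in\Z$. The digits $\xi_k=Ax_k-x_{k+1}\in\Z^d$ take finitely many values, and $x_k=\sum_{i\geq0}A^{-i-1}\xi_{k+i}$. Put $\cP_k=\sigma(\xi_i:i<k)$. The Pinsker algebra $\Pi$ is contained in every $\cP_k$ and every $\sigma(x_k)$. A block of $n$ digits has conditional entropy $nh(\mu)$ given its past, and also given its future. Therefore
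\begin{equation}\label{small}
I(\xi_{-n},\dots,\xi_{-1};\cP_{-n})=o(n),\qquad I(\xi_{-n},\dots,\xi_{-1};x_0)=o(n).
\end{equation}

A \emph{field} is a measurable subspace $F=F(\omega)$ of $V$ with $F\circ T=AF$. Let $\Lambda(F)$ be the expected logarithm of the Jacobian of $A:F\to AF$. This extends the earlier notation and is monotone under inclusion. We identify $V/F$ with $F^\perp$.

\begin{lemma}\label{field}
Every field $F$ is $\Pi$-measurable. If $\mu$ is $T^N$-ergodic, then the law of $F$ is the invariant measure on one orbit of $\cR$, and the span of $F\cap\Z^d$ is almost surely a fixed subspace $W(F)\in\cL$.
\end{lemma}
\begin{proof}
In Pl\"ucker coordinates one sees that $(A_hA_u)^nF$ converges to a subspace fixed by $A_hA_u$. Almost every value of $F$ is recurrent under $A$. It therefore lies in the closure of the $A_e$-orbit of this limit, and is itself fixed by $A_hA_u$. So $F\circ T=A_eF$. Thus $F$ generates an isometric factor, which has zero entropy.

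The orbit $\cR F$ is a $T^N$-invariant function, and the law of $F$ is $\cR$-invariant. This gives the second assertion. Finally, the span of $F\cap\Z^d$ is a field with countably many values. Almost every value is periodic under $A$, hence fixed by $A^N$. So this field is constant.
\end{proof}

Let $\zeta,\zeta_1,\zeta_2,\dots$ be independent vectors with the standard Gaussian law $\gamma$ on $V$, independent of $\omega$. Put $G'=\sum_{i\geq1}A^{-i}\zeta_i$ and $G=\zeta+G'$, so that $AG'$ has the law of $G$. For a field $F$ define
\[
S_n=A^nx_{-n}+G\bmod F,\qquad\cO_n=\cP_{-n}\vee\sigma(S_n),
\]
\[
I_n=I(\zeta;\Pi,S_n),\qquad J_n=J_n(F)=I(\zeta;\cO_n).
\]
Then $I_n\leq J_n\leq I(\zeta;G)<\infty$. Since $S_{n+1}=S_n+A^n\xi_{-n-1}$, the algebras $\cO_n$ decrease to some $\cO_\infty$.

Let $p_n$, $n\leq\infty$, be the density with respect to $\gamma$ of the conditional law of $\zeta$ given $\cO_n$. By the reverse martingale theorem, $\E\|p_n-p_\infty\|_{L^1(\gamma)}\to0$, and $J_n$ decreases to
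\[
c(F):=I(\zeta;\cO_\infty)=\E\int p_\infty\log p_\infty\,d\gamma .
\]

\begin{lemma}\label{rate}
We have $I_n\to c(F)$ and
\begin{equation}\label{hc}
h(F):=\lim_{n\to\infty}\frac1nH([A^nx_{-n}]_F\mid\Pi)=\Lambda(V)-\Lambda(F)-c(F).
\end{equation}
If $F$ is constant, then $h(\mu;F)$ exists and
\begin{equation}\label{feng}
h(\mu;F)=h(F)=h(\mu)-H(\xi_0\mid\cP_0,\ x_0\bmod F).
\end{equation}
\end{lemma}
\begin{proof}
Let $\cA_n$ be one of the three sequences $\Pi$, $\Pi\vee\sigma(\xi_{-n-1})$ and $\cP_{-n}$. Let $\mathsf h_n$ be the conditional differential entropy of $S_n$ given $\cA_n$. The covariance of $G\bmod F$ is bounded above and below, so
\begin{equation}\label{smooth}
\mathsf h_n=H([A^nx_{-n}]_F\mid\cA_n)+O(1).
\end{equation}
The map $A:V/F\to V/AF$ sends $S_n-\zeta$ to $A^{n+1}x_{-n}+AG'\bmod AF$. By stationarity, the latter has conditional differential entropy $\mathsf h_{n+1}$ given $\cA_n$. Therefore
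\begin{equation}\label{telescope}
I(\zeta;\cA_n,S_n)=\mathsf h_n-\mathsf h_{n+1}+\Lambda(V)-\Lambda(F).
\end{equation}
Subtract the same identity for $\Pi$ and sum. This gives
\[
\sum_{n<M}\big(I(\zeta;\cA_n,S_n)-I_n\big)\leq I(\cA_M;S_M\mid\Pi).
\]

For $\cA_n=\Pi\vee\sigma(\xi_{-n-1})$, the right side is at most $H(\xi_0)$, and $I(\zeta;\cA_n,S_n)\geq\max\{I_n,I_{n+1}\}$. So $\sum_n(I_{n+1}-I_n)^+<\infty$, and $I_n$ converges. For $\cA_n=\cP_{-n}$, the right side is $o(M)$ by (\ref{smooth}) and (\ref{small}). So the limit of $I_n$ is $c(F)$. Now (\ref{smooth}) and (\ref{telescope}) give (\ref{hc}).

Let $F$ be constant. By (\ref{small}) we may drop the conditioning in (\ref{hc}), so $h(\mu;F)=h(F)$. For $\cA_n=\cP_{-n}$,
\[
\mathsf h_{n+1}-\mathsf h_n=I(\xi_{-n-1};S_{n+1}\mid\cP_{-n-1})=I(\xi_0;\ x_0+A^{-n-1}G\bmod F\mid\cP_0).
\]
The left side tends to $h(F)$. By data processing and lower semicontinuity of mutual information, the right side tends to $I(\xi_0;x_0\bmod F\mid\cP_0)$. This proves (\ref{feng}).
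\end{proof}

We next describe $p_\infty$. Let $\nu_n$ be the conditional law of $A^nx_{-n}\bmod F$ given $\cP_{-n}$, translated so that the actual value is at the origin. Then $\nu_{n+1}\circ T=A\nu_n$. Let $\phi$ and $\psi$ be the densities of $G$ and $G'$ modulo $F$.

Given $\cO_n$, the conditional law of $G\bmod F$ is the image under $u\mapsto G-u$ of the normalization of $\phi(G-u)\,d\nu_n(u)$. These laws converge weakly almost surely, by the reverse martingale theorem. Fix a typical value of $G$ and divide by the positive continuous function $\phi(G-u)$. We find that suitable multiples of $\nu_n$ converge vaguely to a nonzero Radon measure $\tau$ on $V/F$. Up to positive factors, $\tau$ depends only on $\omega$ and satisfies $\tau\circ T=A\tau$.

The conditional law of $G\bmod F$ given $\cO_\infty$ is described in the same way, with $\tau$ in place of $\nu_n$. Given $\Pi$ and $G\bmod F$, the vector $\zeta$ is independent of $\cO_\infty$. Hence
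\begin{equation}\label{post}
p_\infty(z)=\frac{(\psi*\tau)(G-z)}{(\phi*\tau)(G)}.
\end{equation}
The same reasoning applies, with the same $\tau$, if we add to $G'$ a conditionally independent centred Gaussian vector with $\Pi$-measurable covariance.

\begin{lemma}\label{tangent}
Let $F^+$ be the set of $v\in V$ such that the translate of $\tau$ by $v$ is a multiple of $\tau$. Then $F^+$ is a field containing $F$, and $c(F^+)=c(F)$.
\end{lemma}
\begin{proof}
The set $F^+$ is a closed subgroup containing $F$, and $F^+\circ T=AF^+$. Let $\rho\in(0,\infty]$ be the distance from its identity component to the rest of it. Then $\rho\circ T\geq\lambda\rho$, so $\rho=\infty$ by Poincar\'e recurrence. Thus $F^+$ is a subspace. The logarithm of the multiplier is a linear functional on $F^+$, and $T$ divides its norm by at least $\lambda$. By recurrence it vanishes. So $\tau$ is invariant under $F^+$.

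Data processing gives $c(F^+)\leq c(F)$. Conversely, add to $G'$ a Gaussian vector with covariance $r^2$ times the identity on $F^+\cap F^\perp$, and let $\cO_n^r$ be the new algebras. By invariance of $\tau$, the function (\ref{post}) is unchanged. Hence, for every $m$,
\[
c(F)=I(\zeta;\cO^r_\infty)\leq I(\zeta;\cO_m^r)\leq J_m(F^+)+\frac{\E|S_m|^2}{2r^2}.
\]
In the last step we first reveal $\cP_{-m}$ and $S_m\bmod F^+$. The remaining component is observed with Gaussian noise, and translating this noise by $v$ costs relative entropy $|v|^2/2r^2$. Let $r\to\infty$ and then $m\to\infty$.
\end{proof}

From now on $\mu$ is $T^N$-ergodic. Put $\|v\|_n=\operatorname{dist}(A^nv,A^nF)$, so that $\lambda\|v\|_n\leq\|v\|_{n+1}\leq R\|v\|_n$.

\begin{lemma}\label{coupling}
Let $W=W(F)$ and suppose that $h(F)<h_W(\mu)$. Then there is $c_0>0$ with the following property. For every $n_0$ there are $n>n_0$, $m\geq1$ and, on an extension of $\Omega$, a random vector $t'$ such that, with $t=A^mx_{-m}-x_0$, the pairs $(x_0,t)$ and $(x_0,t')$ have the same law and
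\[
\PP(1\leq\|t-t'\|_n\leq R)\geq c_0 .
\]
\end{lemma}
\begin{proof}
Differences of values of $t$ lie in the set $Y_m$ of integer vectors of norm at most $C^m$. For $v\in Y_m\setminus W$, let $\ell(v)$ be the least $n\in\Z$ with $\|v\|_n\geq1$. Then $\|v\|_{\ell(v)}\leq R$. We claim that all the $\ell(v)$ lie in a nonrandom set $\mathcal N_m$ of $O(m)$ integers, except on an event which depends only on $F$ and has probability $o(1)$.

Let $\|v\|_n^*$ be the maximum of $\operatorname{dist}(A^nv,F')$ over $F'$ in the support of the law of $F$. Define $\ell^*$ from these seminorms in the same way. The subspaces $V_n$ spanned by $\{v\in Y_m:\|v\|_n^*<1\}$ decrease with $n$. By Cramer's rule, each $v\in Y_m\cap V_n$ has $\|v\|^*_n\leq e^{O(m)}$. Hence $\|v\|^*_{n-k}<1$ for a fixed $k=O(m)$. So $\ell^*(v)=n$ implies $v\in V_{n-1}\setminus V_{n+k}$. As $V_n$ changes at most $d$ times, the values of $\ell^*$ lie in $d$ intervals of length $O(m)$.

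For a vector $y$ and a subspace $F'$, the function $O\mapsto\operatorname{dist}(y,OF')^2$ on the torus $\cR$ is a trigonometric polynomial with frequencies in a fixed finite set. For such polynomials $f$, the Haar measure of $\{|f|<\delta\max|f|\}$ is $O(\delta^\theta)$, with $\theta>0$ and the implied constant independent of $f$ (the Remez--Tur\'an inequality \cite{FM}). By Lemma \ref{field},
\[
\PP(\|v\|_n<\delta\|v\|^*_n)=O(\delta^\theta).
\]
Take $n=\ell^*(v)$ and $\delta=e^{-C'm}$ with $C'$ large, and sum over $v$. With probability $1-o(1)$ we obtain $\ell^*(v)\leq\ell(v)\leq\ell^*(v)+O(m)$ for all $v\in Y_m\setminus W$. This proves the claim.

Now condition on $x_0$, which determines $F$, and let $\beta$ be the conditional law of $t$. Let $n\in\mathcal N_m$ with $n>n_0$. Join two atoms $u,u'$ of $\beta$ if $u-u'\notin W$ and $\ell(u-u')=n$. Greedily construct a maximal symmetric measure on the joined pairs whose marginal is at most $\beta$. Let $X_n$ be the set of atoms at which the marginal equals $\beta$. By maximality, every joined pair meets $X_n$. Placing the remaining mass on the diagonal gives a coupling $(t,t')$ of $\beta$ with itself, and
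\[
\PP(1\leq\|t-t'\|_n\leq R)\geq\PP(t\in X_n).
\]
It remains to bound the right side from below for some $n$.

Put $y_n=[2dA^nt]_{A^nF}$ and $M=\lceil2dR\rceil+2$. Let $r_n=y_n\bmod M$ if $t\in X_n$, and let $r_n$ be a blank symbol otherwise. Two atoms with $\ell(u-u')=n$ give different values of $r_n$. Two atoms with $\ell(u-u')\leq n_0$ give different values of $y_{n_0}$. So, off the exceptional event, $x_0$, $y_{n_0}$ and the $r_n$ determine $t\bmod W$. The exceptional event contributes $o(m)$ to the conditional entropy.

For fixed $n_0$, stationarity and (\ref{hc}) give $H(y_{n_0}\mid\Pi)\leq mh(F)+o(m)$. With Lemma \ref{words}(i) and (\ref{small}), we obtain
\[
mh_W(\mu)-o(m)\leq H(t\bmod W\mid x_0)\leq mh(F)+o(m)+\sum_{n\in\mathcal N_m,\ n>n_0}H(r_n).
\]
So for large $m$, some $H(r_n)$ exceeds a positive constant independent of $n_0$. Since $r_n$ takes boundedly many values and is blank unless $t\in X_n$, it follows that $\PP(t\in X_n)\geq c_0$.
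\end{proof}

\begin{lemma}\label{rigid}
If $F^+=F$, then $h(F)\geq h_{W(F)}(\mu)$.
\end{lemma}
\begin{proof}
Let $f_n$ be the conditional density of $A^nx_{-n}+G'\bmod F$ given $\Pi$. Put
\[
q_n(y)(z)=f_n(y-z)\Big/\int f_n(y-z')\,d\gamma(z').
\]
Then $q_n(S_n)$ is the conditional density of $\zeta$ given $\Pi$ and $S_n$. By Pinsker's inequality, $\E\|q_n(S_n)-p_n\|_{L^1(\gamma)}\leq\sqrt{2(J_n-I_n)}$. So Lemma \ref{rate} gives
\begin{equation}\label{qconv}
\E\|q_n(S_n)-p_\infty\|_{L^1(\gamma)}\to0 .
\end{equation}

Suppose that $h(F)<h_{W(F)}(\mu)$. Apply Lemma \ref{coupling}, put $v=A^n(t'-t)$, and move the origin of time forward by $n$. We take the Gaussian vectors independent of $(\omega,v)$. Then $1\leq\operatorname{dist}(v,F)\leq R$ with probability at least $c_0$. Given $\Pi$, the pairs $(S_n,S_{n+m}+v)$ and $(S_n,S_{n+m})$ have the same law. Hence
\[
\E\|q_{n+m}(S_{n+m}+v)-q_n(S_n)\|_{L^1(\gamma)}=\E\|q_{n+m}(S_{n+m})-q_n(S_n)\|_{L^1(\gamma)}.
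\]
Let $n_0\to\infty$, realizing all the vectors $v$ on one extension. By (\ref{qconv}), along a subsequence both $q_{n+m}(S_{n+m})$ and $q_{n+m}(S_{n+m}+v)$ converge to $p_\infty$ in $L^1(\gamma)$ almost surely. By the definition of $q_{n+m}$, the second function is a multiple of the translate of the first by $v$.

With probability at least $c_0$, we have $1\leq\operatorname{dist}(v,F)\leq R$ infinitely often. On this event, pass to a further subsequence along which $v\bmod F\to v_\infty\neq0$. The convergence above holds in $L^1_{\mathrm{loc}}$, and $p_\infty>0$. So $p_\infty$ is a positive multiple of its translate by $v_\infty$. By (\ref{post}), the same is true of $\psi*\tau$.

Up to a Gaussian factor and a linear change of variable, $\psi*\tau$ is the Laplace transform of the measure $\psi\tau$, and so it determines $\tau$. Therefore $v_\infty\in F^+/F$, which is a contradiction.
\end{proof}

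\begin{proof}[\textbf{Proof of Proposition \ref{proj}}]
The limits exist by Lemma \ref{rate}. Put $F_0=V$ and $k_j=H(\xi_0\mid\cP_0,\ x_0\bmod F_j)$. Feng's theorem on ergodic measures for affine iterated function systems \cite[Theorems 1.2 and 1.3]{F2} applies to the maps $v\mapsto A^{-1}(v+\xi)$ and the law of $(\xi_k)$. It states that $\mu$ is exact dimensional, with
\[
\dimH\mu=\sum_{j=1}^s\frac{k_{j-1}-k_j}{\chi_j}.
\]
By (\ref{feng}), this is (\ref{LY}). So far only the ergodicity of $\mu$ has been used.

Now let $\mu$ be $T^N$-ergodic. Lemmas \ref{words} and \ref{cover} show that $h(\mu;F)$ is at most each term on the right of (\ref{minW}). Among the fields $U\supseteq F$ with $c(U)=c(F)$, choose one of maximal dimension. By Lemma \ref{tangent}, $U^+=U$. Let $W=W(U)$, so that $F+W\subseteq U$. By (\ref{hc}) and Lemma \ref{rigid},
\[
h(\mu;F)=h(U)+\Lambda(U)-\Lambda(F)\geq h_W(\mu)+\Lambda(F+W)-\Lambda(F).
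\]
Since $\Lambda(F+W)-\Lambda(F)=\Lambda(W)-\Lambda(W\cap F)$, this proves (\ref{minW}).
\end{proof}

\section{Question}

The sets constructed in Section \ref{sec:gap} are not minimal, and by Theorem \ref{main1} they cannot have the specification property. If $A$ satisfies neither (a) nor (b) of Theorem \ref{main2}, is there a minimal invariant set which carries no measure of full dimension?

\end{document}
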